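\documentclass[a4paper,fleqn,12pt]{article}

\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\half}{\tfrac12}

\title{Chaos at arbitrarily low energy in the $1$:$1$ resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
\noindent
Near an equilibrium in $1{:}1$ resonance a Hamiltonian system with two
degrees of freedom is integrable to every order. The experiments of H\'enon
and Heiles raise the question whether polynomial systems are nevertheless
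chaotic at low energy. We prove that for all but countably many $b$ the
potential $\half(x^2+y^2)+x^2y+by^3$ has horseshoes on an open and dense set
of small energy levels. The same holds for almost every polynomial potential
well of any fixed degree $d\ge3$, with or without the constraint of equal
frequencies, and for almost every polynomial Hamiltonian of degree $d\ge4$ in
$1{:}1$ resonance. No exponentially small quantity has to be estimated. We
continue the separatrices of a resonant island through complex values of the
parameters and the energy, until the return mapping degenerates to a
polynomial automorphism of $\C^2$. There separatrices cannot coincide.
\end{abstract}

\section{Introduction}\label{sec:intro}

At an elliptic equilibrium with two degrees of freedom, normal form theory
produces an integrable approximation of any desired order. Since Poincar\'e
one expects the neglected terms to break its separatrices and to create
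horseshoes, however small the energy. This is known to be generic in spaces
of functions, where a new perturbation can be added at every scale. The
models in actual use are polynomials with a few coefficients, and they offer
no such freedom.

\subsection{Resonant equilibria and horseshoes}

We are mainly concerned with Hamiltonians whose quadratic part is
\begin{equation*}
 H_2=\half(p_x^2+p_y^2+x^2+y^2).
\end{equation*}
The standard example is the H\'enon--Heiles family
\begin{equation}\label{eq:hh}
 H=H_2+x^2y+by^3 .
\end{equation}
The value $b=-\frac13$ was studied numerically in~\cite{hh1964}, and its
formal second integral was constructed in~\cite{gustavson}. The
$S^1$--symmetric normal form of the $1{:}1$~resonance is treated
in~\cite{kummer,cr}, and that of the other resonances
in~\cite{duistermaat}. Han{\ss}mann and Hoveijn~\cite{hh2017} consider
unfoldings of this normal form. They point out that the non-symmetric terms
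should produce chaotic regions, and they name~\eqref{eq:hh} as the
application they have in mind.

The rigorous results on chaos in~\eqref{eq:hh} concern energies near or
above the escape energy~\cite{churchillrod,ragazzo,az}, or perturbations of
an integrable case by Melnikov's method~\cite{kasperczuk}. The theories of
Ziglin and Morales--Ramis exclude second integrals that are meromorphic along
a whole complex solution~\cite{ito,mrs}. They give no information on a small
neighbourhood of the equilibrium. In such a neighbourhood all splittings are
exponentially small~\cite{gl}. Asymptotic formulas have been obtained at
related resonances~\cite{moutsinas,bms}, but they contain a Stokes constant,
which for a given polynomial flow is not known in advance to be non-zero.
Finally, Zehnder~\cite{zehnder} and Genecand~\cite{genecand} showed that
elliptic fixed points of generic analytic mappings are accumulated by
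transverse homoclinic points. Their perturbations involve terms of
arbitrarily high degree.

We prove a theorem of Zehnder's type within each fixed degree, and even
within the one-parameter family~\eqref{eq:hh}. To our knowledge no such
result was available. The basic obstruction is Ushiki's
theorem~\cite{ushiki} that an automorphism of $\C^2$ has no saddle
connections. Return mappings of flows are not entire, so it does not apply
directly. We reach it by analytic continuation in parameters, a device used
for polynomial automorphisms in~\cite{bhi}, followed by a rescaling to a
H\'enon mapping of the kind familiar from homoclinic
bifurcations~\cite{mr}.

The plan is as follows. Section~\ref{sec:informal} describes the result.
Section~\ref{sec:facts} collects what we need about mappings of the plane,
and section~\ref{sec:modes} introduces the return mappings of the normal
modes. In section~\ref{sec:islands} we construct the separatrices of
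resonant islands and formulate the main theorem. It is proved in
section~\ref{sec:proof}, and section~\ref{sec:disco} lists what remains
open.

\subsection{Informal statement of the main theorem}\label{sec:informal}

Let $H$ have a non-degenerate minimum $H(0)=0$. For small $E>0$ the level
$\{H=E\}$ has a component near the origin which is a $3$--sphere. We call $H$
\emph{chaotic at low energy} if, for all $E$ in an open and dense subset of
some interval $(0,E_0)$, this sphere contains a hyperbolic periodic orbit
with a transverse homoclinic orbit. By a potential $V$ we mean the
Hamiltonian $\half(p_x^2+p_y^2)+V(x,y)$.

\begin{theorem}\label{the:informal}
The following systems are chaotic at low energy.
\begin{enumerate}[a)]\itemsep0pt
\item The H\'enon--Heiles system~\eqref{eq:hh}, for all but countably many
$b\in\R$.
\item For each $d\ge3$, almost every polynomial potential of degree at most
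$d$ with quadratic part $\half(x^2+y^2)$.
\item For each $d\ge4$, almost every polynomial Hamiltonian of degree at most
$d$ with quadratic part $H_2$.
\item For each $d\ge3$, almost every polynomial potential of degree at most
$d$ with a non-degenerate minimum $V(0)=0$.
\end{enumerate}
In b), c) and d) the exceptional set is contained in a countable union of
compact sets of Lebesgue measure zero. So it is also meagre.
\end{theorem}

\begin{remark}\strut
\begin{enumerate}[topsep=0ex,itemsep=0pt]
\item By the Smale--Birkhoff theorem these energy levels contain horseshoes
and have positive topological entropy. The horseshoes accumulate on the
equilibrium.
\item An analytic integral is constant on a sphere carrying a
horseshoe~\cite{moser1973}. Hence there is no analytic integral independent
of $H$ in any neighbourhood of the origin. In particular Gustavson's formal
integral for~\eqref{eq:hh} diverges for all but countably many~$b$.
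\item We do not assume that the reduced normal form has a saddle. The
horseshoes are found in the islands around a stable normal mode.
\item There are exceptional values, since~\eqref{eq:hh} is integrable for
$b=\frac13$ and $b=2$. The proof does not locate the exceptional set, and it
does not decide the classical case $b=-\frac13$.
\end{enumerate}
\end{remark}

\section{A few facts about symplectic mappings}\label{sec:facts}

\subsection{Resonant fixed points}

By a \emph{germ} we mean a holomorphic germ $P:(\C^2,0)\to(\C^2,0)$ with
Jacobian determinant one. The trace of $DP(0)$ is denoted by $T$. A number
$\tau=\zeta+\zeta^{-1}$ is \emph{admissible} if $\zeta=e^{2\pi ir/q}$ is a
primitive root of unity of even order $q\ge6$. The admissible numbers form a
countable dense subset of $(-2,2)$.

Let $T$ be close to an admissible $\tau$, and start from linear co-ordinates
$(z,w)$ that diagonalise $DP(0)$. Birkhoff normalisation~\cite{sm} takes $P$
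to the form
\begin{equation}\label{eq:nf}
\begin{aligned}
 z'&=\zeta e^{i\varpi(zw)}\,(z+ic_-w^{q-1})+O_q,\\
 w'&=\zeta^{-1}e^{-i\varpi(zw)}\,(w-ic_+z^{q-1})+O_q .
\end{aligned}
\end{equation}
Here $O_q$ stands for terms of degree at least $q$, and
$\varpi(I)=\varpi(0)+aI+\cdots$ is a polynomial of degree less than $q/2$.
The constant $\varpi(0)$ is a function of $T$ with a simple zero at $\tau$.

We normalise by successive time-one mappings of homogeneous Hamiltonians that
contain only monomials $z^jw^k$ with $q\nmid j-k$. This makes the procedure
unique. It depends holomorphically on $P$ and commutes with rescalings of $z$
and $w$. For a real germ we can take $w=\bar z$. Then $\varpi$ is real and
$c_-=\bar c_+$. Put
\begin{equation*}
 \Delta=a\,c_+c_- .
\end{equation*}
Whether $\Delta$ vanishes does not depend on the choice of $(z,w)$.

\subsection{H\'enon mappings}

The recurrence
\begin{equation}\label{eq:henon}
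 U_{j+1}+U_{j-1}=TU_j-\sigma U_j^2-U_j^3
\end{equation}
defines a polynomial automorphism $(U_{j-1},U_j)\mapsto(U_j,U_{j+1})$ of
$\C^2$. Its germ at the origin has trace $T$.

\begin{lemma}\label{lem:delta}
Let $T=\tau$ be admissible, and let $\sigma=0$ or
$\sigma^2=\frac92(2-\tau)$. Then $\Delta\ne0$ for~\eqref{eq:henon}.
\end{lemma}

\begin{proof}
Substitute $U_j=ze^{ij\phi}+we^{-ij\phi}+\cdots$. The quadratic terms are
\begin{equation*}
 -\frac{2\sigma zw}{2-\tau}
 +\frac{\sigma(z^2e^{2ij\phi}+w^2e^{-2ij\phi})}{(2-\tau)(1+\tau)},
\end{equation*}
and the third order gives
\begin{equation*}
 \tau-2\cos\phi=zw\Big(3-\frac{2\sigma^2(1+2\tau)}{(2-\tau)(1+\tau)}\Big)+\cdots.
\end{equation*}
The bracket is a non-zero multiple of $a$. It equals $3$ or
$-3(2+5\tau)/(1+\tau)$. As $\tau$ is an algebraic integer, $a\ne0$.

Suppose $c_+=0$. Restricting the first co-ordinate to $w=0$ and rescaling
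$z$, we obtain a series $U(z)=z+\sum_{k\ge2}u_kz^k$ with
\begin{equation*}
 (\tau-\zeta^k-\zeta^{-k})\,u_k=[\sigma U^2+U^3]_k,\qquad 2\le k\le q-1,
\end{equation*}
where $[\,\cdot\,]_k$ is the coefficient of $z^k$. These equations determine
$u_2,\dots,u_{q-2}$, and the last one requires $[\sigma U^2+U^3]_{q-1}=0$.
Since $q-1$ is odd, this coefficient is even in $\sigma$. So it is a rational
function of $\zeta$ with rational coefficients. For $\zeta=e^{2\pi i/q}$ and
$\sigma\ge0$ the factors on the left are positive for $2\le k\le q-2$. Then
all $u_k$ are non-negative, those with odd $k$ are positive, and the
coefficient in question is positive. By Galois conjugation it is non-zero for
every primitive $\zeta$. Thus $c_+\ne0$, and $c_-\ne0$ follows on replacing
$\zeta$ by $\zeta^{-1}$.
\end{proof}

We need Ushiki's theorem for complex saddles, and include a proof.

\begin{lemma}\label{lem:ushiki}
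Let $o\ne o'$ be saddle fixed points of a holomorphic automorphism of $\C^2$.
Then $W^u(o)$ and $W^s(o')$ have no holomorphic disc in common.
\end{lemma}

\begin{proof}
The two curves are the images of injective holomorphic immersions
$\Gamma^u,\Gamma^s:\C\to\C^2$. Let $\mathcal O\subset\C$ be the open set of
points near which $\Gamma^u=\Gamma^s\circ\psi$ for a holomorphic function
$\psi$. Suppose it is not empty. The function $\psi$ is well defined and
injective on $\mathcal O$.

Let $\xi_k\in\mathcal O$ tend to a boundary point $\xi$. If $\psi(\xi_k)$ had
a finite limit point, two small embedded discs in $W^u(o)$ and $W^s(o')$
would meet in a set with an accumulation point. They would coincide near it,
giving $\xi\in\mathcal O$. Hence $\psi\to\infty$ at the boundary. By Rad\'o's
theorem $1/\psi$, extended by zero, is holomorphic near $\xi$. So the
boundary of $\mathcal O$ is discrete, and $\psi$ is an injective meromorphic
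function on $\C$, that is, a M\"obius transformation. If it has a finite
pole, then $\Gamma^s$ is bounded and hence constant. Otherwise
$o\in W^s(o')$. Both are impossible.
\end{proof}

\section{Normal modes of the $1{:}1$ resonance}\label{sec:modes}

\subsection{Reduction and the return mapping}\label{sec:return}

Let $H=H_2+H_3+\cdots$ be a polynomial, possibly with complex coefficients.
Its normal form is $H_2+N+O_5$, where $N$ is a quadratic form in the
invariants
\begin{equation*}
 I_1=H_2,\quad I_2=\half(x^2+p_x^2-y^2-p_y^2),\quad
 I_3=xy+p_xp_y,\quad I_4=xp_y-yp_x .
\end{equation*}
For fixed $I_1$ we regard $N$ as a function on the sphere
$I_2^2+I_3^2+I_4^2=I_1^2$. The group $U(2)$ of linear symplectic symmetries
of $H_2$ acts transitively on this sphere. We call $H$ \emph{axial} if the
pole $I_2=-I_1$, which is the oscillation along the $y$--axis, is a critical
point of $N$.

Put $E=\half A^2$ and scale all four variables by $A$. On the level $H=E$
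take the section $p_y=0$ near the scaled point $y=1$, with co-ordinates
$(x,p_x)$. The return mapping is symplectic and holomorphic in $A$ near $0$.
The normalising transformation is $\id+O(A)$ in the scaled variables, so the
return mapping has the form
\begin{equation*}
 \id+A^2X_N+O(A^3),
\end{equation*}
where $X_N$ is $2\pi$ times the reduced vector field of $N$. For axial $H$ we
have $X_N(0)=0$. The number $D=\det DX_N(0)$ is a positive multiple of the
Hessian determinant of $N$ at the pole. If $D\ne0$, the return mapping has a
unique fixed point near $0$, the \emph{normal mode}. Translating it to the
origin we obtain a germ $P$, holomorphic in $A$ and in the coefficients of
$H$, with
\begin{equation}\label{eq:trace}
 2-T=\det(DP(0)-\id)=A^4\big(D+O(A)\big).
\end{equation}

\subsection{Cubic potentials}\label{sec:cubic}

Most of the work is done in the family
\begin{equation}\label{eq:cubic}
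 H^{\omega,\kappa,\gamma}=\half(p_x^2+p_y^2+\omega^2x^2+y^2)
 +\tfrac13y^3+\tfrac{\kappa}{2}x^2y+\tfrac{\gamma}{3}x^3 .
\end{equation}
The plane $x=p_x=0$ is invariant. On it $\ddot y+y+y^2=0$, and the normal
variational equation is
\begin{equation}\label{eq:nve}
 \ddot x+(\omega^2+\kappa y)\,x=0 .
\end{equation}
So the return germ of a periodic orbit in this plane is defined for all
parameter values, and its trace does not depend on $\gamma$.

Let $\omega=1$. Then $H^{1,\kappa,\gamma}$ is axial and~\eqref{eq:trace}
holds for all $\kappa$. The small periodic solutions are
\begin{equation*}
 y=A\cos\phi-\half A^2+\tfrac16A^2\cos2\phi+O(A^3),\qquad
 \dot\phi=1-\tfrac5{12}A^2+O(A^3).
\end{equation*}
Averaging~\eqref{eq:nve} to second order, with
$x=x_1\cos\phi+x_2\sin\phi+O(A)$, gives
\begin{equation*}
 2\dot x_1=A^2\big(\tfrac56-\tfrac7{12}\kappa+\tfrac1{12}\kappa^2\big)x_2,\qquad
 2\dot x_2=-A^2\big(\tfrac56-\tfrac5{12}\kappa-\tfrac5{12}\kappa^2\big)x_1 .
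\end{equation*}
Therefore
\begin{equation}\label{eq:D}
 D(\kappa)=\tfrac{5\pi^2}{144}(1-\kappa)(2+\kappa)(2-\kappa)(5-\kappa).
\end{equation}
We shall use two curves of cubic potentials, both parametrised by $s\in\C$:
\begin{equation}\label{eq:curves}
 \omega=1,\qquad \kappa=1-s^2,\qquad
 \gamma=0\quad\text{or}\quad\gamma=\half s(3-s^2).
\end{equation}
They describe the family~\eqref{eq:hh} as seen from its symmetric normal mode
and from an oblique one, see section~\ref{sec:deduce}.

\section{Resonant islands}\label{sec:islands}

\subsection{Separatrices with complex parameters}

Fix an admissible $\tau$ and a germ $P_0$ with $T=\tau$ and $\Delta\ne0$. Let
$P$ be a germ that is uniformly close to $P_0$ on a fixed ball, and let $I_0$
be the small zero of $\varpi$. A \emph{frame} for $P$ consists of
co-ordinates~\eqref{eq:nf} with $c_+=c_-=c$, and of numbers $m,h\ne0$ with
\begin{equation*}
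 m^2=I_0,\qquad h^2=2qac\,m^q,\qquad |\arg h|<\pi/4 .
\end{equation*}
Frames that differ by a common factor in $z$, $w$ and $m$ are identified.
This leaves finitely many branches of co-ordinates, each depending
holomorphically on $P$ near $P_0$, and $m$ is small on all of them. A frame
defines co-ordinates $(\theta,\rho)$, with $\theta$ modulo $2\pi q$, by
\begin{equation*}
 z=\sqrt I\,e^{i\theta/q},\qquad w=\sqrt I\,e^{-i\theta/q},\qquad
 I=I_0+\frac{h\rho}{qa},\qquad \sqrt{I_0}=m .
\end{equation*}
They are not affected by a linear conjugation of $P$.

\begin{lemma}\label{lem:sep}
For every framed germ close enough to $P_0$, the mapping $f=P^q$ has saddle
fixed points $o_j$ near $(2\pi j,0)$, with $j$ modulo $q$ and
$P(o_j)=o_{j+r}$. The curves $W^u(o_0)$ and $W^s(o_1)$ follow the separatrix
$\rho=2\sin(\theta/2)$ from $o_0$ and $o_1$ respectively until they are
graphs
\begin{equation*}
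 \rho=Y^u(\theta),\qquad \rho=Y^s(\theta)
\end{equation*}
over a fixed disc around $\theta=\pi$. The functions $Y^u$ and $Y^s$ depend
continuously on the framed germ, and holomorphically in holomorphic families.
\end{lemma}

\begin{proof}
Since $q\ge6$ we have $h=O(m^3)$ and $m^{q-2}=O(hm)$. On compact sets of
$(\theta,\rho)$, formula~\eqref{eq:nf} gives
\begin{align*}
 z'w'-zw&=ic(w^q-z^q)+O(m^{q+1})=2cm^q\sin\theta+O(m^{q+1}),\\
 \theta'-\theta&=2\pi r+q\varpi(zw)+O(m^{q-2})=2\pi r+h\rho+O(hm).
\end{align*}
So $P$ is the translation by $(2\pi r,0)$ composed with $\id+h(X+O(m))$,
where $X=(\rho,\sin\theta)$ is the pendulum field. Hence
\begin{equation}\label{eq:near}
 f=\id+qh\,\big(X+O(m)\big).
\end{equation}
The implicit function theorem gives the points $o_j$. Their multipliers are
$\Lambda^{\pm1}$ with $\Lambda=1+qh(1+O(m))$, and the eigenvectors tend to
$(1,\pm1)$. The condition on $\arg h$ implies $|\Lambda|\ge1+|h|$.

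Write $f(o_0+v)=o_0+Lv+qh\,\mathcal R(v)$. Here $\mathcal R=O(v^2)$ is
uniformly bounded and tends to the non-linear part of $X$ as $m\to0$. We
solve $\Gamma(\Lambda\xi)=f(\Gamma(\xi))$ by a series
$\Gamma=o_0+\sum_{k\ge1}\Gamma_k\xi^k$, where $\Gamma_1$ is the unstable
eigenvector with first component $4$. For $k\ge2$,
\begin{equation*}
 \Gamma_k=qh(\Lambda^k-L)^{-1}[\mathcal R(\Gamma-o_0)]_k .
\end{equation*}
The matrices $qh(\Lambda^k-L)^{-1}$ are bounded uniformly in $k$ and $m$,
because $|\Lambda^k-\Lambda^{\pm1}|\ge|h|$. Each of them tends to
$(k-DX(0))^{-1}$. By the method of majorants $\Gamma$ converges on a fixed
disc, and it tends there to the separatrix
\begin{equation*}
 \Gamma_0(\xi)=\big(4\arctan\xi,\;4\xi/(1+\xi^2)\big).
\end{equation*}

Extend $\Gamma$ by $\Gamma(\xi)=f^k(\Gamma(\Lambda^{-k}\xi))$, with $k|h|$
bounded. For $\xi$ in a small neighbourhood of $[0,1]$ the spiral
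$\xi e^{-tqh}$, $t\ge0$, stays away from the singularities $\pm i$ of
$\Gamma_0$, uniformly for $|\arg h|<\pi/4$. By~\eqref{eq:near} and the
convergence of Euler's method, $f^k$ is $O(m)$--close to the flow of $X$ over
the complex time $kqh$ along these orbits. So $\Gamma\to\Gamma_0$ on a fixed
neighbourhood of $[0,1]$. As $\Gamma_0(1)=(\pi,2)$, this yields $Y^u$. The
same argument for $f^{-1}$ at $o_1$ yields $Y^s$. Every step has the stated
dependence on the germ.
\end{proof}

For real near-identity mappings this approximation of invariant curves is
standard, see~\cite{fs}.

\subsection{Split points}

Let $P_\mu$ be a holomorphic family of germs, with $\mu$ in a complex
manifold $M$. For admissible $\tau$ consider the smooth hypersurface
\begin{equation*}
 B_\tau=\{\mu\in M\mid T=\tau,\ dT\ne0\}.
\end{equation*}
Take a point of $B_\tau$ with $\Delta\ne0$. Choose one of the branches of
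co-ordinates with $c_+=c_-$, and put $\hat m=(2qac)^{1/q}m$, so that
$h^2=\hat m^q$. The function $\hat m^2$ is holomorphic on $M$ near our point,
with a simple zero along $B_\tau$. We can therefore use it as a transverse
co-ordinate. The framed germs near the point then form finitely many products
\begin{equation}\label{eq:sector}
 \mathcal U\times S,
\end{equation}
where $\mathcal U$ is a ball in $B_\tau$ and $S$ is a component of
$\{0<|\hat m|<m_0,\ |\arg\hat m^q|<\pi/2\}$. We call these products
\emph{sectors}. On each of them $Y^u-Y^s$ is a holomorphic function of the
parameters and of $\theta$.

\begin{definition}
A point of $B_\tau$ is \emph{split} if $\Delta\ne0$ and there is no sector at
this point on which $Y^u-Y^s$ vanishes identically. A connected component of
$B_\tau$ is \emph{split} if it contains a split point.
\end{definition}

By the identity theorem this does not depend on the size of the sectors.

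\begin{lemma}\label{lem:split}\strut
\begin{enumerate}[i),topsep=0ex,itemsep=0pt]
\item On a split component $\Delta$ does not vanish identically, and every
point with $\Delta\ne0$ is split.
\item Let $M'\to M$ be holomorphic. A split point of the induced family over
$M'$ is mapped to a split point, and a split component into a split
component.
\item Let $P^{(k)}_T$ be holomorphic families of germs, parametrised by their
trace $T$ in a fixed disc around $\tau$. Suppose they converge, uniformly in
$T$ and on a fixed ball, to polynomial automorphisms $G_T$, and that
$\Delta\ne0$ for $G_\tau$. Then $\tau$ is a split point of $P^{(k)}$ for all
large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The sectors at any point of $\mathcal U$ are open subsets of the connected
sets~\eqref{eq:sector}, and each of the latter contains one. So being split
is a locally constant property on $B_\tau\cap\{\Delta\ne0\}$. Removing a
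proper analytic subset from a connected complex manifold leaves it connected.

ii) Every sector at the image point contains the image of a sector at the
original point.

iii) Apply lemma~\ref{lem:sep} with $P_0=G_\tau$. For large $k$ the sectors
of $P^{(k)}$ can be taken of a fixed radius. Suppose that for infinitely many
$k$ we have $Y^u\equiv Y^s$ on one of them. Along a subsequence the branch of
co-ordinates and the sector converge. Fix $\hat m$ in the limit sector and
let $k\to\infty$. We obtain a framed germ $G_T$ with $Y^u\equiv Y^s$. This
contradicts lemma~\ref{lem:ushiki} for $G_T^q$.
\end{proof}

\subsection{Statement of the main theorem}

A subset of $\R^k$ is \emph{thin} if it is contained in a countable union of
zero sets of non-zero holomorphic functions on balls in $\C^k$. A thin set
lies in a countable union of compact null sets. For $k=1$ it is countable.

\begin{theorem}\label{the:main}
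Let $H_\nu$, $\nu\in\C^k$, be a polynomial family of axial Hamiltonians with
quadratic part $H_2$, real for real $\nu$. Suppose that for some polynomial
mapping $s\mapsto\nu(s)$ the family $H_{\nu(s)}$ is one of the two
curves~\eqref{eq:curves}. Then $H_\nu$ is chaotic at low energy for all real
$\nu$ with $D(\nu)>0$ outside a thin set.
\end{theorem}

The companion statement for unequal frequencies reads as follows.

\begin{theorem}\label{the:unequal}
Let $d\ge3$. The potential $\half(\omega^2x^2+y^2)+V_3+\dots+V_d$, with $V_j$
homogeneous of degree $j$ and $0<\omega<1$, is chaotic at low energy for all
$(\omega,V_3,\dots,V_d)$ outside a thin set.
\end{theorem}

\section{Proof of the main theorem}\label{sec:proof}

The argument has four steps.
\begin{enumerate}[1)]\itemsep0pt
\item Show that split components produce real horseshoes.
\item Find split points near a homoclinic limit of the cubic potentials.
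\item Connect these points to low energy within $B_\tau$.
\item Pass to larger families.
\end{enumerate}

\subsection{From split components to horseshoes}

\begin{lemma}\label{lem:cross}
In lemma~\ref{lem:sep} let $P$ be real, with $w=\bar z$ and $m,h>0$. If
$Y^u\not\equiv Y^s$, then the periodic orbit $\{o_j\}$ has a transverse
homoclinic orbit.
\end{lemma}

\begin{proof}
The real plane corresponds to real $(\theta,\rho)$. Suppose first that
$Y^u-Y^s$ does not change sign. Choose $\theta_0$ near $\pi$ where it is
non-zero. Let $C_0$ be the path that runs from $o_0$ along $W^u(o_0)$ to
$\theta=\theta_0$, then along a vertical segment $\ell$, and then along
$W^s(o_1)$ to $o_1$. By~\eqref{eq:near} the arc $f(\ell)$ is almost vertical
and disjoint from $\ell$. The cycle $f(C_0)-C_0$ bounds the region between
the two graphs, $\ell$ and $f(\ell)$. So the integral of $\rho\,d\theta$ over
it is non-zero, and it has the same value over the images of this cycle under
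$P$. Now $C=\sum_{k=0}^{q-1}P^k(C_0)$ is closed, and we conclude that the
integrals of $I\,d\theta$ over $f(C)$ and $C$ differ. This is impossible,
since $I\,d\theta$ is a primitive of a multiple of the area form on a disc
around the origin, and $f$ preserves area.

Hence $Y^u-Y^s$ has a zero of odd order $l$, and $W^u(o_0)$ crosses
$W^s(o_1)$. Applying a power of $P$, we see that $W^u(o_1)$ crosses
$W^s(o_2)$ with the same order. The passage to a transverse intersection is
classical, cf.~\cite{churchillrod}. By Moser's theorem~\cite{moser1956} there
are real analytic co-ordinates at $o_1$ in which
\begin{equation*}
 f(\xi,\eta)=\big(\Lambda(F)\xi,\;\eta/\Lambda(F)\big),\qquad
 F=\xi\eta,\qquad\Lambda(0)>1 .
\end{equation*}
After iteration and changes of sign, the two crossings lie on the positive
$\eta$--axis and the positive $\xi$--axis. As $l$ is odd, both crossing arcs
enter the region $F>0$. There they are given by $\eta=\eta_*(F)$ and
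$\xi=\xi_*(F)$, where $\eta_*$ and $\xi_*$ are power series in $F^{1/l}$ with
positive constant terms. The image of the first arc under $f^k$ meets the
second where
\begin{equation*}
 \log F+k\log\Lambda(F)-\log\xi_*(F)-\log\eta_*(F)=0 .
\end{equation*}
For large $k$ there is a solution $F$ of order $\Lambda(0)^{-k}$. At this
solution $F\,d/dF$ of the left hand side tends to $1$. So $W^u(o_0)$ and
$W^s(o_2)$ intersect transversely. The points $o_0$ and $o_2$ lie on the same
orbit of $P$.
\end{proof}

\begin{proposition}\label{pro:real}
Let $P_{\nu,A}$ be a holomorphic family of return germs of Hamiltonians
$H_\nu$ at energy $\half A^2$. Let it be defined on an open set
$M\subset\C^k\times\C$ and be real for real $(\nu,A)$. Then the following
holds for all real $\nu$ outside a thin set. Suppose that for all small $A>0$
\begin{enumerate}[i),topsep=0ex,itemsep=0pt]
\item $(\nu,A)\in M$, $|T|<2$ and $\partial_AT\ne0$;
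\item if $T(\nu,A)=\tau$ is admissible, then $(\nu,A)$ lies on a split
component of $B_\tau$.
\end{enumerate}
Then $H_\nu$ is chaotic at low energy.
\end{proposition}

\begin{proof}
Consider, for all admissible $\tau$, the points of split components at which
$\partial_AT\ne0$. They are covered by countably many graphs $A=A(\nu)$ over
balls. On each graph $\Delta$ is not identically zero, and we discard the
values of $\nu$ where it vanishes. The remaining points are covered by
countably many smaller graphs, over which the sectors are products
$\mathcal U\times S$ with $\nu$ as co-ordinate on $\mathcal U$. For each
sector choose $\hat m\in S$ and $\theta$ such that
$\nu\mapsto(Y^u-Y^s)(\nu,\hat m,\theta)$ is not identically zero, and discard
its zeros as well. Altogether we have discarded a thin set.

Let $\nu$ be one of the remaining real values and satisfy i) and ii). Let
$A_0>0$ be small with $T(\nu,A_0)$ admissible. In each sector at $(\nu,A_0)$,
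with $\nu$ fixed, $Y^u\equiv Y^s$ holds for at most countably many $\hat m$.
For real $A$ on one side of $A_0$ we have $I_0>0$ in co-ordinates with
$w=\bar z$. Multiplying $z$ by a number of modulus one we make $c_\pm=c$ real
with $ac>0$, and this gives a frame with $m,h>0$. So lemma~\ref{lem:cross}
applies for values of $A$ arbitrarily close to $A_0$. By i) the numbers $A_0$
are dense in an interval $(0,A_1)$. Finally, transverse homoclinic orbits
persist under small changes of the energy.
\end{proof}

\subsection{The H\'enon limit}

Consider the Hamiltonian system
\begin{equation}\label{eq:saddle}
 \ddot Z=Z-Z^2-\tfrac{\kappa}{2}x^2,\qquad
 \ddot x=(n^2-\kappa Z)\,x+\gamma x^2 .
\end{equation}
In the plane $x=\dot x=0$ it has the homoclinic solution
$Z_0=\frac32\cosh^{-2}(t/2)$. For small $\delta>0$ it has a periodic solution
with turning points $Z=\delta$ and $Z\approx\frac32$. Let $P$ be the return
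germ of this periodic solution, within its energy level, on the section
$\dot Z=0$ at $Z=\delta$. We treat two cases:
\begin{equation*}
\begin{array}{lllll}
 n=1, & \kappa_0=1, & \varphi=Z,       & (u,v)=(x,\dot x);\\
 n=2, & \kappa_0=5, & \varphi=Z\dot Z, & (u,v)=(\dot x,-x), & \gamma=0 .
\end{array}
\end{equation*}
In both cases $\ddot\varphi=(n^2-\kappa_0Z)\varphi$ along every solution in
the plane. This solution of the variational equation has $v=0$ at the turning
points. Moreover the system is reversible, and on the sections $\dot Z=0$ a
reversor is given by $R(u,v)=(u,-v)$. For $n=2$ this uses the symmetry
$x\mapsto-x$.

\begin{proposition}\label{pro:limit}
Put $\kappa=\kappa_0+\delta^{2n}\lambda$ and $\gamma=\delta\gamma'$. Rescale
the section by the factor $\delta^{2n}$. As $\delta\to0$ the mapping $P$
converges, uniformly on compact subsets of $\C^2$ and for bounded complex
$(\lambda,\gamma')$, to a mapping linearly conjugate to
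\begin{equation}\label{eq:limit}
 U_{j+1}-2U_j+U_{j-1}=K\big(g_1\lambda U_j+g_2\gamma'U_j^2+g_3U_j^3\big).
\end{equation}
The constants are real, with $g_1<0<g_3$. For $n=1$ we have $K>0$ and
$g_2^2=-2g_1g_3$. For $n=2$ we have $K<0$.
\end{proposition}

\begin{proof}
Let $\Phi_\delta$ be the passage from the section at $Z=\delta$ to the
section $\dot Z=0$ near $Z=\frac32$. On the first we use co-ordinates
$(\alpha,\beta)$ defined by $(u,v)=\delta^n(\alpha,\beta)$, and on the second
we use $(u,v)$. Then
\begin{equation}\label{eq:halfmap}
 P=R\,\Phi_\delta^{-1}R\,\Phi_\delta,\qquad
 \Phi_\delta^*(du\wedge dv)=\delta^{2n}d\alpha\wedge d\beta .
\end{equation}

\emph{Convergence of $\Phi_\delta$.}
Let $(\alpha,\beta)$ vary in a small fixed complex ball, and
$(\kappa,\gamma)$ in a small fixed neighbourhood of $(\kappa_0,0)$. Start at
time $t_0=\log\delta$ with $(x,\dot x)=\delta^n(x_0,\dot x_0)$. The energy
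relation gives $Z(t_0)=\delta(\ell+O(\delta))$, where
$\ell=(1+\dot x_0^2-x_0^2)^{1/2}$ for $n=1$ and $\ell=1$ for $n=2$. Variation
of constants gives
\begin{align*}
 Z(t)&=Z(t_0)\cosh(t-t_0)
   -\int_{t_0}^t\sinh(t-t')\,\big(Z^2+\tfrac\kappa2x^2\big)\,dt',\\
 x(t)&=\delta^n\big(x_0\cosh n(t-t_0)+\tfrac1n\dot x_0\sinh n(t-t_0)\big)\\
   &\qquad+\tfrac1n\int_{t_0}^t\sinh n(t-t')\,\big(\gamma x^2-\kappa Zx\big)\,dt'.
\end{align*}
Use the norm $\sup(e^{-t}|Z|+e^{-nt}|x|)$ on $[t_0,t_1]$. The free terms are
bounded in this norm. On bounded sets the integral terms and their Lipschitz
constants are $O(e^{t_1})$. For a fixed $t_1\ll0$ we thus have a contraction,
uniformly in $\delta$.

By dominated convergence the Picard iterates converge as $\delta\to0$, and so
do the solution and its derivative at $t_1$. The limit solves the equations
with $t_0=-\infty$ and free terms $\half\ell e^t$ and
$\half(x_0+\dot x_0/n)e^{nt}$. It lies on the unstable manifold of the
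origin. Up to a time shift it depends only on
$\chi=(x_0+\dot x_0/n)/\ell^n$. The remaining passage to the second section
takes bounded time. Hence the holomorphic mappings $\Phi_\delta$ converge,
locally uniformly in all variables, to a mapping $\Phi_0$ that factors
through $\chi$.

At $\kappa=\kappa_0$ the derivative of $\Phi_0$ with respect to $\chi$ at the
origin is given by a non-zero multiple of $\varphi_0$, the function $\varphi$
along $Z_0$. At $t=0$ this solution has co-ordinates $(u,v)=(u_1,0)$ with
$u_1\ne0$. So the image of $\Phi_0$ lies on a curve
$v=g(u;\kappa,\gamma)$. At the origin, for $\kappa=\kappa_0$, the first
component of $\Phi_0$ satisfies
\begin{equation*}
 du=k\,d\alpha+k'd\beta
\end{equation*}
with real $k\ne0$. The formula for $\chi$ shows that $k'=k$ for $n=1$ and
$k'=-2k$ for $n=2$.

\emph{The curve $v=g(u)$.}
Take a solution on the unstable manifold that reaches the second section at
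$t=0$. Integrating the derivative of $\varphi_0\dot x-\dot\varphi_0x$ gives
\begin{equation}\label{eq:wronski}
 u_1v=\int_{-\infty}^0\varphi_0\big((\kappa_0Z_0-\kappa Z)\,x+\gamma x^2\big)\,dt .
\end{equation}
At $(\kappa,\gamma)=(\kappa_0,0)$, with $\varepsilon=u/u_1$, we have
$x=\varepsilon\varphi_0+O(\varepsilon^3)$ and
$Z=Z_0+\varepsilon^2Z_2+O(\varepsilon^4)$. Here $Z_2$ is the unique solution
of
\begin{equation*}
 \mathcal LZ_2=-\tfrac{\kappa_0}{2}\varphi_0^2,\qquad
 \mathcal L=\partial_t^2-1+2Z_0,
\end{equation*}
that decays at $-\infty$ and has $\dot Z_2(0)=0$. From
$\dot Z_0^2=Z_0^2-\frac23Z_0^3$ one finds $\mathcal LZ_0=Z_0^2$ and
$\mathcal LZ_0^4=15Z_0^2\dot Z_0^2$. Thus $Z_2=-\half Z_0$ for $n=1$ and
$Z_2=-\frac16Z_0^4$ for $n=2$.

Let $g_1$, $g_2$ and $g_3$ be the coefficients of $(\kappa-\kappa_0)u$,
$\gamma u^2$ and $u^3$ in $g$. By~\eqref{eq:wronski}, with all integrals over
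$(-\infty,0]$,
\begin{equation*}
 g_1=-\frac1{u_1^2}\int Z_0\varphi_0^2<0,\qquad
 g_2=\frac1{u_1^3}\int\varphi_0^3,\qquad
 g_3=-\frac{\kappa_0}{u_1^4}\int Z_2\varphi_0^2>0 .
\end{equation*}
For $n=1$ all three integrals are multiples of $\int Z_0^3$, and
$g_2^2=-2g_1g_3$.

\emph{Rescaling.}
Use $(u,\beta)$ as co-ordinates on the first section, where $u$ is the first
component of $\Phi_\delta$. By~\eqref{eq:halfmap} the second component
satisfies $\partial v/\partial\beta=\delta^{2n}\partial\alpha/\partial u$.
Therefore
\begin{equation*}
 v=g^\delta(u)+\delta^{2n}\beta\,\big(1/k+o(1)\big),
\end{equation*}
where $g^\delta\to g$, and $o(1)$ tends to zero with $\delta$, $u$, $\beta$,
$\kappa-\kappa_0$ and $\gamma$. The linear coefficient of $g^\delta$ does not
depend on $\gamma$. It vanishes at $\kappa=\kappa_0$ for every $\delta$,
because $\varphi$ has $v=0$ on both sections. The quadratic coefficient
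vanishes at $\gamma=0$ by the symmetry $x\mapsto-x$. So
\begin{equation*}
 g^\delta(u)=(g_1+o(1))(\kappa-\kappa_0)u+(g_2+o(1))\gamma u^2+(g_3+o(1))u^3+O(u^4).
\end{equation*}
Now put $(\alpha,\beta)=\delta^n(\alpha',\beta')$, $u=\delta^nU$ and
$v=\delta^{3n}V$. Then $\Phi_\delta$ converges on compact sets to the
polynomial automorphism
\begin{equation*}
 U=k\alpha'+k'\beta',\qquad V=\beta'/k+Q(U),\qquad
 Q(U)=g_1\lambda U+g_2\gamma'U^2+g_3U^3 .
\end{equation*}
The scalings commute with $R$. By~\eqref{eq:halfmap} the limit of $P$ is
\begin{equation*}
 \beta'_{j+1}=\beta'_j+2kQ(U_j),\qquad U_{j+1}=U_j+2k'\beta'_{j+1}.
\end{equation*}
This is~\eqref{eq:limit} with $K=4kk'$.
\end{proof}

The trace of $P$ converges to $2+Kg_1\lambda$. So there is $\delta_0>0$ such
that for $0<\delta\le\delta_0$ we can solve for $\kappa$ in terms of the
trace. This gives univalent functions
\begin{equation*}
 \kappa=\kappa_\delta(T),\qquad |T|<3,\qquad\kappa_\delta(2)=\kappa_0 .
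\end{equation*}
They are real for real $T$ and continuous in $\delta$.

\begin{corollary}\label{cor:end}
Let $\tau$ be admissible. For $T$ near $\tau$ put $\kappa=\kappa_\delta(T)$.
Let $\gamma=0$, or let $n=1$ and
$\gamma=\pm\half(2+\kappa)\sqrt{1-\kappa}$. For all sufficiently small
$\delta$, the point $T=\tau$ of this family is split.
\end{corollary}

\begin{proof}
A complex scaling of $U$ turns~\eqref{eq:limit} into~\eqref{eq:henon} with
\begin{equation*}
 2-T=-Kg_1\lambda,\qquad \sigma^2=-Kg_2^2\gamma'^2/g_3 .
\end{equation*}
If $\gamma=0$ then $\sigma=0$. Otherwise $\gamma'^2\to-\frac94\lambda$, and
$\sigma^2=2Kg_1\gamma'^2=\frac92(2-T)$ in the limit. Now apply
lemma~\ref{lem:delta} and part iii) of lemma~\ref{lem:split}.
\end{proof}

\subsection{From the H\'enon limit to low energy}

Take $\omega=1$ in~\eqref{eq:cubic}. We continue the normal mode in the
complex energy so that its real period is exchanged for the imaginary one.
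Put $W(y)=\half y^2+\frac13y^3$. Since
$W(-\half+\cos\vartheta)=\frac1{12}(1+\cos3\vartheta)$, the turning points at
energy $E=\frac1{12}(1+\cos3\vartheta)$ are
\begin{equation*}
 e=-\half+\cos(\vartheta-\tfrac{2\pi}3),\qquad
 e'=-\half+\cos(\vartheta+\tfrac{2\pi}3),\qquad
 e''=-\half+\cos\vartheta .
\end{equation*}
We have $e=e'$ only if $\sin\vartheta=0$. Otherwise $e''$ lies on the segment
$[e,e']$ only if $\cot\vartheta$ is real and $|\cot\vartheta|\le1/\sqrt3$.

Let $\Theta$ be the union of the upper half plane, a small punctured disc
around $\pi$, and a thin neighbourhood of the interval $(0,\pi/3)$. For
$\vartheta\in\Theta$ the segment $[e,e']$ lifts to a loop on the complex
orbit $p_y^2=2(E-W(y))$. Following nearby orbits along this loop defines a
return germ on the section $p_y=0$ at $y=e$. It is holomorphic in
$(\kappa,\gamma,\vartheta)$. Reversing the orientation of the loop conjugates
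the germ by the linear reversor, so the orientation plays no role. The trace
$T(\kappa,\vartheta)$ satisfies
\begin{equation}\label{eq:exact}
 T(1,\vartheta)=2\qquad\text{for all }\vartheta,
\end{equation}
because for $\kappa=1$ the function $x=y$ is a periodic solution
of~\eqref{eq:nve}.

Near $\vartheta=\pi$ we have $e\approx A$, so $A$ is a local co-ordinate. Up
to scaling the germ is that of section~\ref{sec:return}. As $\vartheta$
increases to $\pi/3$ along the real axis, $e=-\delta$ tends to $0$ from below
and $e'\to-\frac32$. Time is then imaginary along the loop. Replacing $t$ by
$it$ and putting $Z=-y$, we obtain~\eqref{eq:saddle} with $n=1$. Up to a
linear conjugation the germ is that of proposition~\ref{pro:limit}.

\begin{proposition}\label{pro:connect}
Take either of the curves~\eqref{eq:curves} and consider the family of germs
with parameters $(s,\vartheta)\in\C\times\Theta$. Fix a small $s_1\ne0$. For
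all admissible $\tau$ close enough to $2$, the four points $(s_1,A)$ with $A$
small and $T=\tau$ lie on split components of $B_\tau$.
\end{proposition}

\begin{proof}
By~\eqref{eq:exact} we have $\kappa\ne1$ on the set $T=\tau$. So every path
in $\{(\kappa,\vartheta)\mid T=\tau,\ \partial_\kappa T\ne0\}$ lifts through
$\kappa=1-s^2$ to a path in $B_\tau$. In view of corollary~\ref{cor:end} and
part ii) of lemma~\ref{lem:split}, it suffices to join the four points by
such paths to the points $(\kappa_\delta(\tau),\delta)$ with $\delta$
arbitrarily small. We do this in three pieces.

Near $(\kappa,A)=(1,0)$ write $2-T=A^4\tilde D(\kappa,A)$. Then
$\tilde D(1,A)=0$ by~\eqref{eq:exact}, and
$\partial_\kappa\tilde D(1,0)\ne0$ by~\eqref{eq:D}. So $(\tilde D,A)$ are
co-ordinates on a bidisc $|\tilde D|<r_1$, $|A|<r_2$. In this bidisc the set
$T=\tau$ is the graph $\tilde D=(2-\tau)/A^4$ over the annulus
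$((2-\tau)/r_1)^{1/4}<|A|<r_2$. It is connected, and $\partial_\kappa T\ne0$
on it. For $s_1$ small and $\tau$ close to $2$ it contains our four points.
It also contains a point with $A=r_2/2$, whose $\kappa$ tends to $1$ as
$\tau\to2$.

The holomorphic function $\partial_\kappa T(1,\vartheta)$ on $\Theta$ is
non-zero at $A=r_2/2$ and at $\delta=\delta_0$. Its zeros are isolated, so we
can join these two values of $\vartheta$ by a path that avoids them. For
$\tau$ close to $2$ the implicit function theorem gives a unique solution
$\kappa$ of $T=\tau$ near $1$ along this path. It starts on the annulus and
ends at $\kappa_{\delta_0}(\tau)$.

The last piece is the curve $(\kappa_\delta(\tau),\delta)$ with
$0<\delta\le\delta_0$.
\end{proof}

\subsection{Larger families}

\begin{proof}[Proof of theorem~\ref{the:main}]
The germs of section~\ref{sec:return} are defined on an open set $M$,
consisting of the pairs $(\nu,A)$ with $D(\nu)\ne0$ and $A\ne0$ small,
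locally uniformly in $\nu$. The complement of the zero set of the polynomial
$D$ in $\C^k$ is connected. Given a real $\nu$ with $D(\nu)>0$, join it in
this complement to $\nu(s_1)$ by a path, with $s_1$ as in
proposition~\ref{pro:connect}.

Let $\tau$ be admissible and close to $2$. By~\eqref{eq:trace} the equation
$T=\tau$ has exactly four small solutions $A$ at each point of the path. They
are simple and vary continuously. So the point $(\nu,A)$ with $A>0$ small and
$T=\tau$ is joined within $B_\tau$ to one of the four points over $\nu(s_1)$.
These lie on split components, by proposition~\ref{pro:connect} and part ii)
of lemma~\ref{lem:split}. This is condition ii) of
proposition~\ref{pro:real}. Condition i) follows from~\eqref{eq:trace} and
$D(\nu)>0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{the:unequal}]
We may discard $\omega=\half$. Let $j\in\{0,1\}$ be such that
$j<2\omega<j+1$. Write $\nu=(\omega,\nu')$ with $\nu'=(V_3,\dots,V_d)$, and
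define the scaled return mapping as in section~\ref{sec:return}. At $A=0$ it
is linear with trace $2\cos2\pi\omega\in(-2,2)$. So its fixed point persists,
and we have germs $P_{\nu,A}$ with $T=2\cos2\pi\omega+O(A)$.

For $H^{\omega,0,0}$ we have
$T=2\cos\big(2\pi\omega(1+\frac5{12}A^2+\cdots)\big)$. Hence the coefficient
of $A^2$ in $T$ vanishes only for a thin set of $\nu$. Outside this set
condition i) of proposition~\ref{pro:real} holds.

To check condition ii), fix $\nu$. Choose a ball in $\nu'$--space that
contains both $\nu'$ and the cubic part of $H^{\omega,0,0}$. For $\tau$ close
to $2\cos2\pi\omega$, the equation $T=\tau$ determines the frequency near
$\omega$ as a holomorphic function on the product of this ball and a fixed
disc in the $A$--plane. The graph stays connected when $A=0$ is removed. It
contains real points with $A<0$ that belong to Hamiltonians $H^{\omega,0,0}$.
By part ii) of lemma~\ref{lem:split} it suffices to show that these points
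lie on a split component for the family $H^{\omega,\kappa,0}$. We use the
parameters $(\omega^2,\kappa,\delta)$ in a complex neighbourhood of
$\R^2\times(0,1)$, where $y=-1+\delta$ is the left turning point of the
normal mode.

For real parameters~\eqref{eq:nve} is Hill's equation with spectral parameter
$\omega^2$. We use its standard properties~\cite{mw}. Number the stability
intervals from $0$. On each of them $\partial T/\partial\omega^2\ne0$, and
$T$ takes every value in $(-2,2)$ once. So $T=\tau$ defines, in the interval
number $j$, a real surface in $B_\tau$ that is a graph over $\R\times(0,1)$.
This surface is connected and contains the points just found.

Now put $n=j+1$, $\omega^2=\kappa-n^2$ and $Z=y+1$. The equations of motion
become~\eqref{eq:saddle} with $\gamma=0$. We claim that the point
$\kappa=\kappa_\delta(\tau)$ lies on our surface. Between $\kappa_0$ and
$\kappa_\delta(\tau)$ we have $|T|<2$. So this point lies in a stability
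interval adjacent to the periodic eigenfunction $\varphi$. For $n=1$ this
eigenfunction has no zeros, and the interval is number $0$. For $n=2$ it has
two zeros per period, so the interval is number $1$ or $2$. In this case
$Kg_1>0$, which gives $\kappa_\delta(\tau)<\kappa_0$. The coefficient
$\kappa Z-4$ increases with $\kappa$, so by Sturm's comparison theorem the
interval is number $1$. This proves the claim, and corollary~\ref{cor:end}
completes the proof.
\end{proof}

\subsection{Proof of theorem~\ref{the:informal}}\label{sec:deduce}

\emph{Part a).}
For $b\ne0$ a scaling turns~\eqref{eq:hh} into $H^{1,\kappa,0}$ with
$\kappa=2/(3b)$. If $b<-\frac13$ or $b>\frac23$, then $-2<\kappa<1$ and
$D>0$. Theorem~\ref{the:main} applies with $\nu=\kappa$.

For $-\frac13<b<\frac23$ put $s=\sqrt{2-3b}$. The gradient of $x^2y+by^3$ at
$(s,1)$ is $2(s,1)$, so the line through $(s,1)$ is invariant. Take it as the
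new $y$--axis. The Hessian at $(s,1)$ has the transverse eigenvalue $6b-2$.
The values of the cubic at $(s,1)$ and $(-1,s)$ have the ratio
$2:s(3-s^2)$. So after scaling we get
\begin{equation*}
 \kappa=3b-1=1-s^2,\qquad\gamma=\half s(3-s^2).
\end{equation*}
Again $-2<\kappa<1$, and theorem~\ref{the:main} applies with $\nu=s$. Thin
subsets of $\R$ are countable.

\emph{A remark for the other parts.}
Suppose that every Hamiltonian in a class of dimension $k+l$ is obtained from
a real member of a $k$--parameter family by a linear transformation, taken
from finitely many smooth $l$--parameter families of transformations. Then a
thin set of parameters gives rise to a subset of the class that lies in a
countable union of compact null sets. The set $\{D=0\}$ is thin. So in b) and
c) it suffices to bring every Hamiltonian into an axial family with $D\ge0$.

\emph{Part b), $d=3$.}
Use the three-parameter family $V_3=c_0y^3+c_1x^2y+c_2x^3$. Every $V_3\ne0$
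can be rotated into this family in such a way that its maximum on the unit
circle is attained at $(0,1)$. Scale to $c_0=\frac13$. The second derivative
of $V_3$ along the circle at this point is $\kappa-1$. It is at most $0$, and
it is at least $-3$ by Bernstein's inequality for trigonometric polynomials
of degree three. So $-2\le\kappa\le1$ and $D\ge0$.

\emph{Part b), $d\ge4$.}
By reversibility $N$ is even in $I_4$. So the potential is axial as soon as
the derivative of $N$ in the direction $I_3$ vanishes at the pole. The
average of $xy^3$ over the flow of $H_2$ is $\frac38I_3(I_1-I_2)$. The
condition therefore expresses the coefficient of $xy^3$ as a polynomial in
the other coefficients. The axial potentials thus form a polynomial family of
co-dimension one, which contains all $H^{1,\kappa,0}$.

On the sphere, $N$ is a polynomial of degree at most two in $(I_2,I_3)$,
defined on a closed disc. Such a polynomial attains its maximum or its
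minimum on the boundary circle $I_4=0$. A rotation of the $(x,y)$--plane
moves this point to the pole, and then $D\ge0$.

\emph{Part c).}
There are now two conditions for being axial. In the same way they determine
the coefficients of $xy^3$ and $p_xy^3$. A maximum of $N$ can be moved to the
pole by an element of $U(2)$, taken from one of two local sections over the
sphere. These are two-parameter families.

\emph{Part d).}
A rotation and a scaling of time bring every potential with distinct
frequencies into the form of theorem~\ref{the:unequal}. These transformations
depend on two parameters, so the same dimension count applies. The potentials
with equal frequencies form a closed null set. \qed

\section{Discussion}\label{sec:disco}

The normal form of the $1{:}1$~resonance describes the periodic orbits of
short period and most of the invariant tori near the equilibrium.
Theorem~\ref{the:informal} shows that, for almost every polynomial system, it
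fails to describe the whole flow on any neighbourhood. The reason is found
far away from the real low energy regime. A saddle connection that held
identically would survive the exchange of the two periods of the normal mode,
and would end up as a saddle connection of a cubic H\'enon mapping.

The method gives no size for the splitting, and it leaves three questions
open. The first concerns individual systems, above all the value
$b=-\frac13$. Analytic continuation needs a parameter besides the energy, so
it cannot exclude that a given system is exceptional. It is natural to expect
that the integrable values are the only exceptions in~\eqref{eq:hh}.

The second is whether every small energy level is chaotic. We follow each
chain of islands only near its birth at the normal mode. This yields an open
and dense set of energies, but not one of full measure.

The third concerns a prescribed frequency ratio other than $1{:}1$.
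Theorem~\ref{the:unequal} settles all but countably many ratios, since a
non-zero holomorphic function on a ball vanishes identically on at most
countably many hyperplanes $\omega=\text{const}$. To treat a specific
resonance $k{:}l$ one needs a path to a H\'enon limit along which the
frequencies stay fixed. For the $1{:}1$~resonance the exact solution
behind~\eqref{eq:exact} provides such a path.

\end{document}
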